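\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\Res}{Res}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
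\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Gibbs dynamics for the cubic Szeg\H{o} equation]
{Uniqueness of the Gibbs dynamics for the cubic Szeg\H{o} equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the renormalised cubic Szeg\H{o} equation on the circle with the
Gaussian initial datum $\sum_{n\geq0}g_nz^n/\sqrt{n+1}$. This datum is almost
surely not square integrable, and compactness arguments give stationary
solutions without uniqueness. We prove that these solutions are unique, that
they form a global measure preserving flow, and that the whole sequence of
Galerkin approximations converges to this flow in probability. We also represent
the solutions explicitly in terms of a random spectral shift function whose steps
have independent exponential lengths.
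\end{abstract}

\maketitle

\section{Introduction}\label{sec.a}

\subsection{The cubic Szeg\H{o} equation}

Let $L^2_+$ be the Hardy space of functions $u=\sum_{n\geq0}u_nz^n$ on the unit
circle, with $\norm{u}^2=\sum\abs{u_n}^2$, and let $\Pi:L^2\to L^2_+$ be the
orthogonal projection. We write $H^s_+$ for the corresponding Sobolev spaces.
The cubic Szeg\H{o} equation is
\begin{equation}
i\partial_tu=\Pi(\abs{u}^2u).
\label{a1}
\end{equation}
It was introduced by G\'erard and Grellier \cite{GG1}, who solved it in
$H^{1/2}_+$. The flow was extended to BMO in \cite{GK} and to $L^2_+$ in \cite{GP2}.

Let $S$ be the multiplication by $z$ in $L^2_+$. The anti-linear Hankel operators
$$
H_uf=\Pi(u\overline f),\qquad K_u=S^*H_u=H_uS
$$
are Lax operators for \eqref{a1}. Their squares differ by an operator of rank one:
\begin{equation}
K_u^2=H_u^2-(\cdot,u)u.
\label{a2}
\end{equation}
Among the conserved quantities are $\norm{u}^2$, $\norm{u}_{L^4}^4$ and
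$$
Q(u)=\Tr H_u^2=\sum_{n\geq0}(n+1)\abs{u_n}^2 .
$$

\subsection{The Gaussian measure and admissible solutions}

Let $\mu$ be the probability measure under which the $u_n$ are independent centred
complex Gaussian variables with $\E\abs{u_n}^2=1/(n+1)$. Formally
$d\mu=e^{-Q}du$, so $\mu$ is expected to be invariant. However, $\mu$-almost every
$u$ lies in $H^{-s}_+$ for all $s>0$ but not in $L^2_+$, and the equation has to be
renormalised. Multiplying a solution of \eqref{a1} by $e^{2it\norm{u}^2}$, we get a
solution of
\begin{equation}
i\partial_tu=\calN(u),\qquad
\calN(u)=\Pi(\abs{u}^2u)-2\norm{u}^2u=\sum_{n\geq0}\calN_n(u)z^n.
\label{a3}
\end{equation}
Let $\Pi_M$ be the projection onto the span of $1,z,\dots,z^M$. For a function $F$
of $u$ put $F^M=F\circ\Pi_M$. As $M\to\infty$, the functions $\calN_n^M$ converge
in $L^2(\mu)$ (see the Appendix); we keep the notation $\calN_n$ for the limit. In
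the same sense we define the renormalised energy and mass
$$
\calE(u)=\norm{u}_{L^4}^4-2\norm{u}^4,\qquad
\calM(u)=\sum_{n\geq0}\Bigl(\abs{u_n}^2-\frac1{n+1}\Bigr).
$$

\begin{definition}
An \emph{admissible solution} is a random process $v(t)=\sum v_n(t)z^n$,
$t\in\bbR$, on any probability space, which has continuous coefficients and the
following properties.
\begin{enumerate}[\rm (a)]
\item
For some $q<\infty$ and every $T>0$, we have
$\E\abs{F(v(t))}\leq C_T\norm{F}_{L^q(\mu)}$ for all Borel functions $F$ and all
$\abs{t}\leq T$.
\item
Almost surely, $v_n(t)=v_n(0)-i\int_0^t\calN_n(v(t'))\,dt'$ for all $n$ and $t$.
\end{enumerate}
\end{definition}

Condition (a) holds, in particular, if every $v(t)$ has the law $\mu$.

Let $\Phi^M_t$ be the flow of the Galerkin system
$i\partial_tu=\Pi_M\calN(\Pi_Mu)$. It is Hamiltonian and conserves $Q^M$, $\calM^M$
and $\calE^M$. By Liouville's theorem, it preserves $\mu$.

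\subsection{Main results}

Burq, Thomann and Tzvetkov \cite{BTT} constructed stationary solutions at this
regularity for the half-wave and Szeg\H{o} equations, as limits in law of
subsequences of Galerkin approximations. This method leaves open whether the
solution is determined by its initial value, whether it defines a flow, and whether
the approximations converge. Our main result answers these questions for the
Szeg\H{o} equation.

\begin{theorem}\label{thm.main}
There is a Borel map $u\mapsto(\Phi_tu)_{t\in\bbR}$, defined $\mu$-a.e., with
$\Phi_0u=u$ and with values in $C(\bbR;H^{-s}_+)$ for all $s>0$, such that:
\begin{enumerate}[\rm (i)]
\item
$\Phi_tu$ is an admissible solution on the probability space given by $\mu$. For
all $t,t'$, the map $\Phi_t$ preserves $\mu$, $\calM$ and $\calE$, and
$\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$ $\mu$-a.e.
\item
Every admissible solution $v$ almost surely satisfies $v(t)=\Phi_tv(0)$ for all $t$.
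\item
For all $s,T>0$, we have
$\sup_{\abs{t}\leq T}\norm{\Phi^M_tu-\Phi_tu}_{H^{-s}}\to0$ in $\mu$-probability as
$M\to\infty$.
\end{enumerate}
\end{theorem}

By (i), every probability measure of the form $\varphi(\calM,\calE)\,d\mu$ is
invariant too. This covers the Gibbs measures built from $\calE$ with a cut-off
in $\calM$.

Our second result describes the solutions. Let $a_j,b_j,\psi_j,\wt\psi_j$, $j\geq1$,
be independent random variables, with $a_j,b_j$ exponential of mean $1/j$ and
$\psi_j,\wt\psi_j$ uniform on $\bbR/2\pi\bbZ$. Put
$$
d_1=0,\quad \wt d_j=d_j+a_j,\quad d_{j+1}=\wt d_j+b_j,\qquad
\gamma=\sum_{j\geq1}(b_j-a_j).
$$
Almost surely $d_j\to\infty$, $a_j+b_j\to0$ and the last series converges. Let
$\xi$ be the indicator function of $\bigcup_j[d_j,\wt d_j]$. We will see that
\begin{equation}
D(\zeta)=\lim_{N\to\infty}d_{N+1}^{1/2}\prod_{j=1}^N\frac{d_j-\zeta}{\wt d_j-\zeta}
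\label{a4}
\end{equation}
is almost surely a meromorphic function with zeros $d_j$ and poles $\wt d_j$. Set
\begin{gather*}
\alpha_j=-\Res_{d_j}\frac1D,\qquad \wt\alpha_j=\Res_{\wt d_j}D,
\\
\psi_j(t)=\psi_j+t(\gamma-d_j),\qquad \wt\psi_j(t)=\wt\psi_j-t(\gamma-\wt d_j).
\end{gather*}
For $k\geq0$, a \emph{path} is a sequence of positive integers
$(j_0,l_1,j_1,\dots,l_k,j_k)$. Its \emph{depth} is the largest of the numbers
$d_{j_r}$, $\wt d_{l_r}$.

\begin{theorem}\label{thm.main2}
For all $k$ and $t$, the sum over the paths of depth less than $y$ in
\begin{equation}
u^\infty_k(t)=\sum_{\rm paths}
\frac{\prod_{r=0}^k\alpha_{j_r}e^{-i\psi_{j_r}(t)}\,
\prod_{r=1}^k\wt\alpha_{l_r}e^{-i\wt\psi_{l_r}(t)}}
{\prod_{r=1}^k(\wt d_{l_r}-d_{j_{r-1}})(\wt d_{l_r}-d_{j_r})}
\label{a5}
\end{equation}
converges in mean square as $y\to\infty$. The random series
$u^\infty(0)=\sum u_k^\infty(0)z^k$ has the law $\mu$, and
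$u^\infty(t)=\Phi_tu^\infty(0)$ almost surely. For $\mu$-a.e.\ $u$, each Fourier
coefficient of $\Phi_tu$ is a real analytic and Besicovitch almost periodic function
of $t$.
\end{theorem}

\begin{remark}
The usual way to construct an invariant flow, going back to Bourgain \cite{B}, is
perturbative. For the fractional Schr\"odinger equation on the circle with
dispersion $\abs{\partial_x}^\beta$, it has been carried out for $\beta>1$; see
\cite{ST,LW}. Equation \eqref{a3} has no dispersion, and Oh \cite{Oh} showed that
randomisation produces no nonlinear smoothing for the Szeg\H{o} equation. Under
$\mu$ the variable $\calN_n$ is in fact larger than $u_n$ by a factor of order
$\log n$, so the problem is critical for the probabilistic scaling of \cite{DNY}.
Another critical problem, the cubic Schr\"odinger equation with white noise data,
is treated in the recent preprint \cite{NLS}. Gaussian measures carried by $L^2_+$
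are studied for \eqref{a1} in \cite{CT}.
\end{remark}

The following questions are not settled here.
\begin{itemize}
\item
Do the solutions of the untruncated equation \eqref{a3} with the data $\Pi_Mu$
also converge to $\Phi_tu$?
\item
Does Theorem~\ref{thm.main} hold for the half-wave equation with its Gibbs measure?
\end{itemize}

\subsection{Outline of the proof of Theorem~\ref{thm.main}}

We start from an idea of G\'erard and Pushnitski \cite{GP1}. For a class of positive
Hankel operators, they take as the spectral datum the \emph{spectral shift function}
(SSF) of the pair \eqref{a2}. The spectral measures are recovered from the SSF by
the exponential formula for the perturbation determinant, and the symbol is
recovered from the compressed shift. An SSF with values in $[0,1]$ is reached as a
weak limit of the $\{0,1\}$-valued SSFs of finite rank operators.

We use this scheme for random operators whose norms tend to infinity. On the
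manifold of symbols of rank $N$ we put the measure $e^{-Q}\,d\mathrm{vol}$, which
is exactly invariant. The corresponding SSF, read downwards from the top of the
spectrum, is the function $\xi$ defined above. It approaches the constant $1/2$
weakly, at an exponential rate. From this we deduce that the finite rank solutions
converge to \eqref{a5}, and that large time frequencies carry exponentially small
weight (Section~\ref{sec.c}). Integration by parts and the trace formulas show that
the limit has the law $\mu$ and solves \eqref{a3} (Section~\ref{sec.d}). So we have
\emph{one} stationary solution which is analytic in time.

In Section~\ref{sec.e} we show that, for \emph{every} admissible solution, the
$m$th time derivative of $v_k(t)$ is $(\calL^mu_k)(v(t))$. Here
$\calL^mu_k\in L^2(\mu)$ does not depend on the solution, so its norm can be
estimated on the solution \eqref{a5}. Consequently all admissible solutions are
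analytic in time, and uniqueness follows (Section~\ref{sec.f}). This last step is a
form of Nelson's method of analytic vectors \cite{N}.

\subsection{Notation}

The inner product is linear in the first argument. A \emph{polynomial} in $u$ is a
polynomial in finitely many of the variables $u_n,\overline{u_n}$. We write
$\norm{\cdot}_\mu$ for the norm of $L^2(\mu)$. The notation $A\lesssim B$ means
$A\leq CB$ with a non-random constant $C$ independent of the rank $N$.

\section{Random Hankel operators of finite rank}\label{sec.b}

\subsection{The spectral data}

Let $\calV_N$ be the set of all $u$ such that $H_u^2$ and $K_u^2$ have rank $N$ and
their non-zero eigenvalues, denoted by $\lambda_j$ and $\wt\lambda_j$ respectively,
satisfy
\begin{equation}
\lambda_1>\wt\lambda_1>\lambda_2>\dots>\lambda_N>\wt\lambda_N>0.
\label{b1}
\end{equation}
The two operators have the same range. By \eqref{a2} and \eqref{b1}, none of their
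eigenvectors in this range is orthogonal to $u$. We choose unit eigenvectors $f_j$,
$\wt f_j$ so that $(u,f_j)=w_j^{1/2}>0$ and $(u,\wt f_j)=\wt w_j^{1/2}>0$, and we
define the angles by
$$
H_uf_j=\lambda_j^{1/2}e^{i\psi_j}f_j,\qquad
K_u\wt f_j=\wt\lambda_j^{1/2}e^{-i\wt\psi_j}\wt f_j.
$$
The next statement is due to G\'erard and Grellier; see \cite[Theorem 1.1]{GG2} and
\cite[Chapters 1, 2 and 7]{GG3}.

\begin{proposition}\label{prp.GG}
\begin{enumerate}[\rm (i)]
\item
$\calV_N$ is an open subset of the complex $2N$-dimensional manifold of irreducible
fractions $A/B$, where $\deg A<N=\deg B$, $B(0)=1$ and $B$ has no zeros in the
closed unit disc. The eigenvalues and the angles define a diffeomorphism of
$\calV_N$ onto the product of the cone \eqref{b1} and $(\bbR/2\pi\bbZ)^{2N}$. It
takes the symplectic form $\Im(\cdot,\cdot)$ to a constant multiple of
$\sum_j(d\lambda_j\wedge d\psi_j+d\wt\lambda_j\wedge d\wt\psi_j)$.
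\item
The flow of \eqref{a1} preserves $\calV_N$ and the eigenvalues, and
$\partial_t\psi_j=\lambda_j$, $\partial_t\wt\psi_j=-\wt\lambda_j$.
\item
For $\abs{z}\leq1$ one has $u(z)=\sum_lX_l$, where $(X_l)$ is the unique solution of
\begin{equation}
\sum_{l=1}^N
\frac{\lambda_j^{1/2}-z\wt\lambda_l^{1/2}e^{-i(\psi_j+\wt\psi_l)}}{\lambda_j-\wt\lambda_l}X_l
=e^{-i\psi_j},\qquad 1\leq j\leq N.
\label{b2}
\end{equation}
\end{enumerate}
\end{proposition}

Let $\nu_N$ be the probability measure on $\calV_N$ proportional to $e^{-Q}$ times
the symplectic volume, and let $\E_N$ be the corresponding expectation. Introduce
the spacings $a_j=\lambda_j-\wt\lambda_j$ and $b_j=\wt\lambda_j-\lambda_{j+1}$, with
$\lambda_{N+1}=0$. Then $Q=\sum_jj(a_j+b_j)$. Hence, under $\nu_N$, the spacings and
the angles are distributed as the variables $a_j,b_j,\psi_j,\wt\psi_j$, $j\leq N$, of
the introduction. We use these variables to realise all the $\nu_N$ on one
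probability space. Thus $u^{(N)}\in\calV_N$ has the angles $\psi_j,\wt\psi_j$ and the
eigenvalues
$$
\lambda_j=\Lambda-d_j,\qquad\wt\lambda_j=\Lambda-\wt d_j,\qquad\Lambda=d_{N+1}.
$$
The SSF of the pair \eqref{a2} at a point $\Lambda-y\in(0,\Lambda)$ equals $\xi(y)$.

\subsection{The perturbation determinant and the trace formulas}

At the point $\Lambda-\zeta$, the perturbation determinant of the pair \eqref{a2} is
\begin{equation}
\Delta(\zeta)=\prod_{j=1}^N\frac{d_j-\zeta}{\wt d_j-\zeta}
=\exp\Bigl(-\int_0^\Lambda\frac{\xi(y)}{y-\zeta}\,dy\Bigr).
\label{b3}
\end{equation}
Put $p_j=w_j/\lambda_j=\abs{(f_j,1)}^2$ and $p_0=1-\sum_{j\geq1}p_j\geq0$. Since the
perturbation has rank one,
\begin{equation}
\begin{gathered}
\Delta(\zeta)=1+\sum_{l=1}^N\frac{\wt w_l}{\zeta-\wt d_l},\qquad
\frac1{\Delta(\zeta)}=1-\sum_{j=1}^N\frac{w_j}{\zeta-d_j},
\\
\frac1{(\zeta-\Lambda)\Delta(\zeta)}=\frac{p_0}{\zeta-\Lambda}+\sum_{j=1}^N\frac{p_j}{\zeta-d_j}
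\end{gathered}
\label{b4}
\end{equation}
(cf.\ \cite[Section 3]{GP1}). In particular, the weights do not depend on the angles.

Take the traces of $H_u^2-K_u^2$ and of $H_u^4-K_u^4$. The second one equals
$2\norm{\Pi\abs{u}^2}^2-\norm{u}^4=\norm{u}_{L^4}^4$. So
$$
\norm{u}^2=\sum_{j\leq N}a_j,\qquad
\norm{u}_{L^4}^4=\sum_{j\leq N}(\lambda_j^2-\wt\lambda_j^2)
=\Bigl(\sum_{j\leq N}a_j\Bigr)^2+2\sum_{j\leq l\leq N}a_jb_l.
$$
Each of the last two terms has the mean $(\sum_{j\leq N}j^{-1})^2+\sum_{j\leq N}j^{-2}$.
Therefore
\begin{equation}
\E_N\norm{u}^2=\sum_{j=1}^N\frac1j,\qquad \E_N\calE=0.
\label{b5}
\end{equation}

\subsection{The compressed shift}

By \eqref{a2}, the matrix
$$
U_{jl}=(f_j,\wt f_l)=\frac{(w_j\wt w_l)^{1/2}}{\wt d_l-d_j}
$$
is real and orthogonal. On $\Ran H_u$ we have $S^*=K_uH_u^{-1}$, and so
$$
S^*f_j=\sum_lV_{jl}\,e^{-i(\psi_j+\wt\psi_l)}\wt f_l,\qquad
V_{jl}=(\wt\lambda_l/\lambda_j)^{1/2}U_{jl}.
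$$
It follows that $V$ is a contraction. From $(H_uf_j,1)=(u,f_j)$ we get
$(f_j,1)=p_j^{1/2}e^{-i\psi_j}$. Expanding $u_k=((S^*)^ku,1)$, we find
\begin{equation}
\begin{gathered}
u_k=\sum_{\pi}c_\pi\exp\Bigl(-i\sum_{r=0}^k\psi_{j_r}-i\sum_{r=1}^k\wt\psi_{l_r}\Bigr),
\\
c_\pi=w_{j_0}^{1/2}\,V_{j_0l_1}U_{j_1l_1}\cdots V_{j_{k-1}l_k}U_{j_kl_k}\,p_{j_k}^{1/2},
\end{gathered}
\label{b6}
\end{equation}
where $\pi$ runs over the paths with entries at most $N$.

Let $u^{(N)}(t)$ be the solution of \eqref{a3} with the datum $u^{(N)}$. By
\eqref{b6}, multiplication of $u$ by $e^{i\theta}$ replaces $\psi_j$, $\wt\psi_j$ by
$\psi_j-\theta$, $\wt\psi_j+\theta$. So Proposition~\ref{prp.GG}(ii) shows that the
angles of $u^{(N)}(t)$ are
$$
\psi_j+t(\gamma_N-d_j),\quad\wt\psi_j-t(\gamma_N-\wt d_j),\qquad
\gamma_N=\Lambda-2\norm{u^{(N)}}^2=\sum_{j\leq N}(b_j-a_j).
$$
Given the spacings, these angles are independent and uniform. Thus $u^{(N)}(t)$ has
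the law $\nu_N$ for every $t$.

\section{Inverse spectral problem: the limit of infinite rank}\label{sec.c}

\subsection{Estimates for the SSF and for the weights}

We measure the weak closeness of $\xi$ to $1/2$ by
$$
\Xi(y)=\int_y^\Lambda(\xi(y')-\tfrac12)\,dy',\qquad
Z=1+\sup_{0\leq y\leq\Lambda}e^{y/32}\abs{\Xi(y)}.
$$

\begin{lemma}\label{lma.c1}
We have $\E Z^8\lesssim1$.
\end{lemma}

\begin{proof}
For $d_j\leq y\leq d_{j+1}$ we have $\abs{\Xi(y)}\leq Y_j$, where
$$
Y_j=a_j+b_j+\Bigl\lvert\sum_{j<i\leq N}(a_i-b_i)\Bigr\rvert.
$$
The Marcinkiewicz--Zygmund inequality gives $\E Y_j^{16}\lesssim j^{-8}$. Also,
$\E e^{d_{j+1}/2}=\prod_{i\leq j}(1-\frac1{2i})^{-2}\lesssim j$. By the
Cauchy--Schwarz inequality,
$$
\E(Z-1)^8\leq\sum_{j\leq N}\E\bigl(e^{d_{j+1}/4}Y_j^8\bigr)\lesssim\sum_{j\geq1}j^{1/2-4}<\infty.
\qedhere
$$
\end{proof}

Put $L=1+\Lambda$ and consider three vectors in $\bbR^N$:
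$$
x^1=(L^{-1/2}w_j)_j,\qquad x^2=(L^{1/2}p_j)_j,\qquad x^3=(L^{1/2}\wt w_l)_l.
$$
We assign the depth $d_j$ to an index $j$ of an eigenvalue of $H_u^2$, and the depth
$\wt d_l$ to an index $l$ of an eigenvalue of $K_u^2$. Let $\chi_y$ be the coordinate
projection onto the indices of depth at least $y$. Fix $\delta=1/200$.

\begin{lemma}\label{lma.c2}
For $i=1,2,3$ and all $y\geq0$ we have
$\norm{\chi_yx^i}_{\ell^2}\lesssim Z^2e^{-\delta y}$.
\end{lemma}

\begin{proof}
\emph{Step 1.}
Put $\eta_0(y)=\min(1,Ze^{-y/32})$. Let $\zeta=y+i\eta$, where $0\leq y\leq\Lambda$
and $\eta_0(y)\leq\eta\leq1$. We claim that
\begin{equation}
\Bigl\lvert\int_0^\Lambda\frac{\xi(y')-1/2}{y'-\zeta}\,dy'\Bigr\rvert\leq\log Z+C.
\label{c1}
\end{equation}
Let $y_0=32\log Z$. If $y\leq y_0+1$, then $\eta\geq1/2$. Hence
$\abs{y'-\zeta}\geq\max(\abs{y'-y},1/2)$ for all $y'\leq y_0$. So the range
$y'\leq y_0$ contributes at most $1+\log(1+y_0)\leq\log Z+C$.

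If $y_0<\Lambda$, we integrate by parts over $[y_0,\Lambda]$, where
$\abs{\Xi}\leq\eta_0\leq1$ and $\Xi(\Lambda)=0$. The result is at most
$$
2+\int_{y_0}^\Lambda\frac{\eta_0(y')}{(y'-y)^2+\eta^2}\,dy'.
$$
This is bounded, because $\eta_0(y')\leq2\eta$ for $\abs{y'-y}\leq1$. We have
proved \eqref{c1}.

\emph{Step 2.}
By \eqref{b3} and \eqref{c1},
$$
\abs{\Delta(\zeta)}^{\pm1}\lesssim Z\,\Bigl\lvert\frac{\zeta}{\Lambda-\zeta}\Bigr\rvert^{\pm1/2}.
$$
Here $\abs{\zeta}$ is comparable to $1+y$, and
$$
L\geq\abs{\Lambda-\zeta}\geq\frac\eta2(1+\Lambda-y)\geq\frac{\eta L}{2(1+y)}.
$$
The mass that a positive measure gives to $[y-\eta,y+\eta]$ is at most $2\eta$ times
the modulus of the imaginary part of its Cauchy transform at $\zeta$. We apply this
to the three functions in \eqref{b4}. It follows that, for each $i$, the sum of the
entries of $x^i$ with depths in $[y-\eta,y+\eta]$ is $\lesssim Z\eta^{1/2}(1+y)$.

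We use this bound with $\eta=\eta_0$ for a single entry, and with $\eta=1$ for the
sum over an interval of unit length. Thus the sum of the squares of the entries with
depths in $[y,y+1]$ is $\lesssim Z^{5/2}(1+y)^2e^{-y/64}$. Summation over
consecutive intervals completes the proof.
\end{proof}

\subsection{Convergence of the finite rank solutions}

Let $u^{(N)}_k(t;y)$ be the part of the sum \eqref{b6} for $u_k^{(N)}(t)$ which comes
from the paths of depth less than $y$. Let $u_k^\infty(t;y)$ be the same part
of \eqref{a5}.

\begin{lemma}\label{lma.c3}
For all $N$, $t$ and $y\geq0$,
\begin{equation}
\E\abs{u^{(N)}_k(t)-u^{(N)}_k(t;y)}^2\leq C_ke^{-\delta y}.
\label{c2}
\end{equation}
\end{lemma}

\begin{proof}
At most $k!(k+1)!$ paths give the same exponential in \eqref{b6}. Averaging over the
angles and using Lemma~\ref{lma.c1}, we see that it suffices to prove
\begin{equation}
\sum_{\operatorname{depth}\pi\geq y}c_\pi^2\leq C_kZ^8e^{-\delta y}.
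\label{c3}
\end{equation}
We have
$$
c_\pi^2=x^1_{j_0}\,V^2_{j_0l_1}U^2_{j_1l_1}\cdots V^2_{j_{k-1}l_k}U^2_{j_kl_k}\,x^2_{j_k}.
$$
Let $\mathsf M$ be one of the matrices with the entries $U_{jl}^2$ or $V_{jl}^2$, or
the transpose of one of them. Its row and column sums are at most $1$, so $\mathsf M$
is a contraction in $\ell^2$. If $\abs{\wt d_l-d_j}\geq1$, then
$U_{jl}^2\leq x^1_jx^3_l$ and $V_{jl}^2\leq x^2_jx^3_l$. By Lemma~\ref{lma.c2}, every
vector $x$ therefore satisfies
$$
\norm{\chi_y\mathsf Mx}\leq\norm{\chi_{y-1}x}+CZ^4e^{-\delta y}\norm{x}.
$$
By induction, for any $r$ such matrices,
$$
\norm{\chi_y\mathsf M_r\cdots\mathsf M_1x^1}\leq C_rZ^6e^{-\delta y}.
$$
Since $\norm{x^2}\lesssim Z^2$, the paths whose entry in a given position has depth
at least $y$ contribute at most $C_kZ^8e^{-\delta y}$. Summing over the $2k+1$
positions, we obtain \eqref{c3}.
\end{proof}

\begin{proposition}\label{prp.c4}
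The limits \eqref{a4} and \eqref{a5} exist, and $u_k^{(N)}(t)\to u_k^\infty(t)$ in
probability for all $k$ and $t$. The bound \eqref{c2} also holds for $u^\infty$.
\end{proposition}

\begin{proof}
For $N'>N$ and $\abs{\zeta}<d_{N+1}$, the ratio of the expressions in \eqref{a4} with
the indices $N'$ and $N$ is
$$
\exp\Bigl(-\int_{d_{N+1}}^{d_{N'+1}}\Bigl(\frac{\xi(y)-1/2}{y-\zeta}+\frac{\zeta}{2y(y-\zeta)}\Bigr)dy\Bigr).
$$
The function $\xi-1/2$ almost surely has a bounded primitive. So this ratio tends to
$1$ locally uniformly as $N,N'\to\infty$, and $D$ exists.

By \eqref{b4}, we have $\Lambda^{-1/2}w_j\to\alpha_j$ and
$\Lambda^{1/2}\wt w_l\to\wt\alpha_l$. Also, $\lambda_j/\Lambda\to1$,
$\wt\lambda_l/\Lambda\to1$ and $\gamma_N\to\gamma$. Hence each term of \eqref{b6} for
$u_k^{(N)}(t)$ converges to the corresponding term of \eqref{a5}. There are finitely
many paths of depth less than $y$, so $u_k^{(N)}(t;y)\to u_k^\infty(t;y)$ almost
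surely. All the remaining assertions follow from \eqref{c2} and Fatou's lemma.
\end{proof}

\section{Identification of the limit}\label{sec.d}

\subsection{Integration by parts}

By Proposition~\ref{prp.GG}(i) and a count of dimensions, the tangent space to
$\calV_N$ at $u=A/B$ is
$$
\calT=\{A_1/B^2:\deg A_1\leq2N-1\}.
$$
It is invariant under $S^*$, and it contains $u$, $u^2$ and $(zu)'$. Let $P$ be the
orthogonal projection of $L^2_+$ onto $\calT$, and let $P^\perp=I-P$.

For a function $F$ of $u$, put
$\nabla F=\sum_n(\partial F/\partial\overline{u_n})z^n$. We say that $F$ has
\emph{charge} $q$ if the substitution $u_n\mapsto e^{i(n+1)\theta}u_n$ multiplies $F$
by $e^{iq\theta}$. Write
$$
W=\abs{u}^2-\norm{u}^2=\sum_{j\neq0}W_jz^j.
$$
Then $u_n$ and $\calN_n$ have charge $n+1$, and $W_j$ has charge $j$. The next
identity is the classical KMS condition \cite{GV}. What needs proof is the absence of
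boundary terms.

\begin{lemma}\label{lma.d1}
Let $F$ and $G$ be linear combinations of polynomials and of the functions $W_j$,
$\calN_n$, and let $F$ have charge $q$. Then
\begin{equation}
q\,\E_NF\overline G=\E_N\bigl[(P\nabla\overline G,\nabla\overline F)-(P\nabla F,\nabla G)\bigr].
\label{d1}
\end{equation}
\end{lemma}

\begin{proof}
Since $H^{1/2}_+\subset L^4$, the functions $F^M$, $G^M$, their conjugates and their
gradients are bounded by $C(1+Q)^C$ uniformly in $M$. They converge pointwise on
$\calV_N$ as $M\to\infty$. So we may assume that $F$ and $G$ are polynomials.

Up to a constant factor, the Poisson bracket of $\calV_N$ is
$$
\{F,G\}=(P\nabla G,\nabla\overline F)-(P\nabla F,\nabla\overline G).
$$
As $\nabla Q=(zu)'\in\calT$, we have $\{F,Q\}=qF$. Take a smooth
$\phi:\bbR\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and put
$$
\phi_\eps=\phi\bigl(1/(\eps Q)\bigr)\prod_{j\leq N}\phi(a_j/\eps)\phi(b_j/\eps).
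$$
This function has compact support in $\calV_N$, so
$\{F,\phi_\eps\overline Ge^{-Q}\}$ has zero integral with respect to the symplectic
volume. Thus \eqref{d1} will follow once we show that
$\E_N\abs{G\{F,\phi_\eps\}}\to0$ as $\eps\to0$.

The first factor of $\phi_\eps$ contributes $O(\eps)$. A spacing $a$ (one of the
$a_j,b_j$) contributes at most
\begin{equation}
C\eps^{-1}\,\E_N\bigl(\mathbf 1_{a<2\eps}\abs{G\{F,a\}}\bigr).
\label{d2}
\end{equation}
Here $\{F,a\}$ is a linear combination of the derivatives of $F$ in the angles
conjugate to the eigenvalues that enter $a$. By \eqref{b6}, $F$ is a trigonometric
polynomial of fixed degree in the angles. Bernstein's inequality gives
$\abs{\{F,a\}}\leq C(1+Q)^C$. By dominated convergence, \eqref{d2} tends to zero
provided that $\{F,a\}\to0$ as $a\to0$ with the other spacings fixed.

For $a=b_N=\wt\lambda_N$ this is clear from \eqref{b2}, where $\wt\psi_N$ disappears
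in the limit. Otherwise $a=\abs{\lambda_j-\wt\lambda_l}$ for some $j,l$. Multiply the
$j$th equation of \eqref{b2} by $\lambda_j-\wt\lambda_l$. For small $z$, this equation
becomes $X_l=0$ in the limit. The remaining system contains neither $\psi_j$ nor
$\wt\psi_l$. It is invertible for small $z$, because at $z=0$ its matrix is a Cauchy
matrix with rescaled rows. Hence the derivatives of every $u_n$ in $\psi_j$ and
$\wt\psi_l$ tend to zero, as required.
\end{proof}

Identity \eqref{d1} also holds for the law $\mu_J$ of $\Pi_Ju$ under $\mu$, with
$P=\Pi_J$. In that case it is the usual Gaussian integration by parts.

\subsection{The law of the limit}

Put $\eps_n=\norm{P^\perp z^n}$.

\begin{lemma}\label{lma.d2}
We have $\E_N\eps_n^2\to0$ as $N\to\infty$, and
\begin{equation}
\E_N\abs{u_n}^{2p}\leq p!\,(n+1)^{-p},\qquad p=1,2,\dots
\label{d3}
\end{equation}
For every polynomial $G$ we have $\E_NG\to\int G\,d\mu$. For every $t$, the law of
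$u^\infty(t)$ is $\mu$.
\end{lemma}

\begin{proof}
With $F=u_n$, identity \eqref{d1} gives
\begin{equation}
(n+1)\,\E_Nu_nG=\E_N(\nabla G,Pz^n)
\label{d4}
\end{equation}
for every polynomial $G$. Taking $G=\overline{u_n}\abs{u_n}^{2p-2}$, we obtain
\eqref{d3} by induction. For $p=1$ we obtain
\begin{equation}
(n+1)\,\E_N\abs{u_n}^2=\E_N\norm{Pz^n}^2=1-\E_N\eps_n^2.
\label{d5}
\end{equation}
Divide this by $n+1$, sum over $n$ and compare with \eqref{b5}. Since
$\sum_n\norm{Pz^n}^2=2N$, the result is
$$
\sum_{n<N}\frac{\E_N\eps_n^2}{n+1}=\sum_{n\geq N}\frac{\E_N\norm{Pz^n}^2}{n+1}\leq2.
$$
The $S^*$-invariance of $\calT$ gives $Pz^{n+1}=PSPz^n$, so $\eps_n$ is
non-decreasing in $n$. Therefore $\E_N\eps_n^2\leq2/\sum_{n<j\leq N}j^{-1}\to0$.

Now \eqref{d3} and \eqref{d4} show that
$$
(n+1)\,\E_Nu_nG=\E_N\,\partial G/\partial\overline{u_n}+o(1).
$$
Together with its complex conjugate, this is the recursion which determines the
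moments of $\mu$. By induction on the degree, all moments converge. The last
assertion follows from Proposition~\ref{prp.c4}, since a Gaussian law is determined
by its moments.
\end{proof}

\subsection{The equation for the limit}

We must show that the high frequencies, whose law under $\nu_N$ is not Gaussian,
leave no extra term in the equation. Call a function $F$ on $H^{1/2}_+$ \emph{tame} if
the $F^M$ are polynomials which converge in $L^2(\mu)$, and
$$
\lim_{M\to\infty}\limsup_{N\to\infty}\E_N\abs{F-F^M}^2=0.
$$
Polynomials are tame. By Lemma~\ref{lma.d2}, we have $\E_NFG\to\int FG\,d\mu$ for
tame $F$ and $G$.

\begin{lemma}\label{lma.d3}
The functions $W_j$ and $\calN_n$ are tame.
\end{lemma}

\begin{proof}
Write $[F]=\norm{\nabla\overline F}^2-\norm{\nabla F}^2$. If $F$ has charge $q$, then
by \eqref{d1}
\begin{equation}
q\,\E\abs{F}^2=\E[F]-\E\norm{P^\perp\nabla\overline F}^2+\E\norm{P^\perp\nabla F}^2,
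\label{d6}
\end{equation}
both for $\nu_N$ and for $\mu_J$. By Lemma~\ref{lma.d2}, we have
$\E_N\norm{P^\perp\nabla G}^2\to0$ for every polynomial $G$.

\emph{Step 1.}
Let $M\geq j\geq1$ and $F=W_j-W_j^M=\sum_{l>M-j}u_{l+j}\overline{u_l}$. Since
$\nabla W_j=(S^*)^ju\in\calT$, the last term of \eqref{d6} tends to zero as
$N\to\infty$. Further, $[F]=\sum_{M-j<l\leq M}\abs{u_l}^2$. By \eqref{d3},
$$
\limsup_{N\to\infty}\E_N\abs{F}^2\leq1/(M-j+2).
$$
So $W_j$ and $W_{-j}=\overline{W_j}$ are tame.

\emph{Step 2.}
Differentiation gives
\begin{equation}
\nabla\calN_n=(S^*)^n(u^2)-2u_nu,\qquad
\nabla\overline{\calN_n}=2\Pi(Wz^n)-2\overline{u_n}\,u.
\label{d7}
\end{equation}
In particular, $\nabla\calN_n\in\calT$ on $\calV_N$. We have
$\norm{W}^2=\norm{u}_{L^4}^4-\norm{u}^4$ and
$(\abs{u}^2u,z^n)=\calN_n+2\norm{u}^2u_n$. Hence
\begin{align*}
\norm{\nabla\overline{\calN_n}}^2&=2\norm{u}_{L^4}^4-2\norm{u}^4+4\sum_{j=1}^n\abs{W_j}^2
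-8\Re(\calN_n\overline{u_n})-4\abs{u_n}^2\norm{u}^2,
\\
\norm{\nabla\calN_n}^2&=\norm{u}_{L^4}^4-\sum_{j<n}\abs{(u^2)_j}^2
-4\Re(\calN_n\overline{u_n})-4\abs{u_n}^2\norm{u}^2.
\end{align*}
Subtracting, we get
\begin{equation}
[\calN_n]+4\Re(\calN_n\overline{u_n})
=\calE+4\sum_{j=1}^n\abs{W_j}^2+\sum_{j<n}\abs{(u^2)_j}^2.
\label{d8}
\end{equation}
Fix $M\geq n$, and put
$$
F=\calN_n-\calN_n^M,\qquad R=[F]+4\Re(F\overline{u_n})-\calE.
$$
The cross terms in $[F]$ involve only finitely many Fourier coefficients of the
gradients \eqref{d7}, and these coefficients are tame by Step 1. So, by \eqref{d8},
$R$ is a finite sum of products of two tame functions.

We now apply \eqref{d6} to $F'=F-\frac2{n+1}u_n$; the correction is chosen to cancel
the term $\calN_n\overline{u_n}$, which is not yet under control. By \eqref{d7}, both
$\calN_n$ and $\calN_n^M$ have the derivative $-2\abs{u_n}^2$ in $u_n$. Thus
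$\partial F/\partial u_n=0$ and $[F']=[F]+4(n+1)^{-2}$. Using \eqref{d5}, we obtain
\begin{equation}
(n+1)\,\E\abs{F}^2=\E R+\E\calE+\frac{4\,\E\eps_n^2}{(n+1)^2}
-\E\norm{P^\perp\nabla\overline{F'}}^2+\E\norm{P^\perp\nabla F}^2.
\label{d9}
\end{equation}
For $\nu_N$, the second term on the right vanishes by \eqref{b5}. The third and the
fifth tend to zero, and the fourth is non-positive. Therefore
\begin{equation}
\limsup_{N\to\infty}\,(n+1)\,\E_N\abs{F}^2\leq\int R\,d\mu.
\label{d10}
\end{equation}

\emph{Step 3.}
To compute the last integral, we write \eqref{d9} for $\mu_J$, $J\geq M$, and let
$J\to\infty$. Now $\eps_n=0$, and by \eqref{d7}
$$
\E\norm{P^\perp\nabla\overline{F'}}^2=4\sum_{J-n<j\leq J}\E\abs{W_j}^2\to0.
$$
Wick's formula gives $\E\calE=-2\sum_{j\leq J+1}j^{-2}\to-\pi^2/3$. It also gives
$$
\E\norm{P^\perp\nabla F}^2=\sum_{j>J+n}\E\abs{(u^2)_j}^2
=2\sum_{\substack{1\leq i,l\leq J+1\\ i+l>J+n+2}}\frac1{il}\longrightarrow\frac{\pi^2}3.
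$$
Indeed, by induction on $J$, the sum of $1/(il)$ over $i,l\leq J+1$ with $i+l>J+1$
equals $\sum_{j\leq J+1}j^{-2}$, and the $n+1$ omitted diagonals contribute
$O(J^{-1}\log J)$.

The two constants cancel, so $\int R\,d\mu=(n+1)\norm{\calN_n-\calN_n^M}_\mu^2$. This
tends to zero as $M\to\infty$, and \eqref{d10} shows that $\calN_n$ is tame.
\end{proof}

\begin{proposition}\label{prp.d4}
The process $u^\infty$ has a version which is an admissible solution. For each $k$,
the function $t\mapsto u_k^\infty(t)$ is smooth in mean square, and
\begin{equation}
\bigl(\E\abs{\partial_t^mu_k^\infty(t)}^2\bigr)^{1/2}\leq C_k^{m+1}m!,\qquad m\geq0.
\label{d11}
\end{equation}
\end{proposition}

\begin{proof}
By Proposition~\ref{prp.c4} and \eqref{d3}, we have
$G(u^{(N)}(t))\to G(u^\infty(t))$ in mean square for every polynomial $G$. By
Lemma~\ref{lma.d3}, the same holds for $G=\calN_n$, with bounds uniform in $t$. So we
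can pass to the limit in the integral form of \eqref{a3}. This gives a version of
$u^\infty$ with continuous coefficients which satisfies (b). Condition (a) holds by
Lemma~\ref{lma.d2}.

Given the spacings, \eqref{a5} is an orthogonal expansion in the characters
$\mathbf e$ of the torus of angles:
$$
u_k^\infty(t)=\sum_{\mathbf e}C_{\mathbf e}\,e^{-it\omega_{\mathbf e}}\,\mathbf e,
\qquad
\omega_{\mathbf e}=\gamma-\sum_{r=0}^kd_{j_r}+\sum_{r=1}^k\wt d_{l_r}.
$$
Define a measure on $\bbR$ by
$\tau=\E\sum_{\mathbf e}\abs{C_{\mathbf e}}^2\delta_{\omega_{\mathbf e}}$. A path of
depth less than $y$ has $\abs{\omega_{\mathbf e}}\leq\abs{\gamma}+(k+1)y$. Hence
$$
\tau\{\abs{\omega}>(k+2)y\}\leq\E\bigl(\abs{u_k^\infty(0)}^2\mathbf 1_{\abs{\gamma}>y}\bigr)
+\E\abs{u_k^\infty(0)-u_k^\infty(0;y)}^2.
$$
We have $\E e^{\pm\gamma/2}=\prod_j(1-\frac1{4j^2})^{-1}<\infty$. By the
Cauchy--Schwarz inequality and Proposition~\ref{prp.c4}, the right hand side is at
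most $C_ke^{-\delta y}$. Thus $u_k^\infty$ is smooth in mean square, and
$\E\abs{\partial_t^mu_k^\infty}^2=\int\omega^{2m}\,d\tau$ satisfies \eqref{d11}.
\end{proof}

\section{The Liouville operator}\label{sec.e}

\subsection{A logarithmic bound}

For a polynomial $F$, put
\begin{equation}
\calL F=\sum_{n\geq0}\Bigl(-i\calN_n\frac{\partial F}{\partial u_n}
+i\overline{\calN_n}\frac{\partial F}{\partial\overline{u_n}}\Bigr)\in L^2(\mu).
\label{e1}
\end{equation}
We estimate $\calL$ by writing it in terms of creation and annihilation operators, as
is done in \cite{GuP} for the stochastic Burgers equation. We use the notation of the
Appendix.

\begin{lemma}\label{lma.e1}
Let $F$ be a polynomial of degree at most $d$ in $u_n,\overline{u_n}$, $n\leq M$. Then
$$
\norm{\calL F}_\mu\leq C_d\log(M+2)\norm{F}_\mu.
$$
\end{lemma}

\begin{proof}
We insert \eqref{A4} into \eqref{e1}. The term $-2\calM u_n$ contributes
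$2i\calM\,\Theta F$, where
$\Theta=\sum_n(u_n\partial_{u_n}-\overline{u_n}\partial_{\overline{u_n}})$. The
operator $i\Theta$ generates the phase rotations, so
$\norm{\Theta F}_\mu\leq d\norm{F}_\mu$. By \eqref{A1}, this contribution has norm at
most $C_d\norm{F}_\mu$.

Let $\calL_0$ be the contribution of the Wick product. For
$\mathbf j=(j_1,\dots,j_4)\in(\bbZ\setminus\{0\})^4$, put $h(\mathbf j)=1/12$ if
$\sum j_r=0$ and exactly two of the $j_r$ are positive, and $h(\mathbf j)=0$
otherwise. The Wick product in \eqref{A4} is the derivative in $\overline{u_n}$ of
$\calE_0=\sum h(\mathbf j)\wick{x_{j_1}x_{j_2}x_{j_3}x_{j_4}}$. Therefore
$$
\calL_0=i\sum_{j\neq0}j\,\frac{\partial\calE_0}{\partial x_j}\,\mathsf A_j
=i\sum_{\mathbf j}h(\mathbf j)\sum_{r=1}^4j_r\,
\wick{\textstyle\prod_{r'\neq r}x_{j_{r'}}}\,\mathsf A_{j_r}.
$$
Expanding the Wick products, we arrive at
$$
\calL_0=i\sum_{I\subset\{1,2,3,4\}}\ \sum_{\mathbf j}h(\mathbf j)
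\Bigl(\sum_{r\in I}j_r\Bigr)\prod_{r\notin I}\mathsf B_{j_r}\prod_{r\in I}\mathsf A_{j_r}.
$$
The terms with $\abs{I}=0$ and $\abs{I}=4$ vanish. Each of the other terms has the
form \eqref{A2}, with the kernel
$$
h(\mathbf j)\,p\,\abs{j_1j_2j_3j_4}^{-1/2},\qquad
p=\sum_{r\in I}j_r=-\sum_{r\notin I}j_r.
$$
As an operator from the variables $(j_r)_{r\in I}$ to the variables
$(j_r)_{r\notin I}$, this kernel is an orthogonal sum of blocks indexed by $p$. By
\eqref{A3}, the squared Hilbert--Schmidt norm of a block is at most
$$
p^2\kappa_{\abs{I}}(p)\,\kappa_{4-\abs{I}}(p)\lesssim\log^2(2+\abs{p}).
$$
Only the blocks with $\abs{p}\leq3(M+1)$ act on $F$. The lemma follows from
\eqref{A2}.
\end{proof}

\subsection{Time derivatives of admissible solutions}

Let $\calP_d$ be the set of all $F\in L^2(\mu)$ with the following property: there
are $C,\sigma>0$ and polynomials $F_i$ of degree at most $d$ in the modes
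$n\leq2^i$ such that $\norm{F-F_i}_\mu\leq C2^{-\sigma i}$ for all $i\geq1$.

\begin{lemma}\label{lma.e2}
The operator $\calL$ extends to a map from $\calP_d$ to $\calP_{d+2}$. If
$F\in\calP_d$ and $v$ is an admissible solution, then for every $t$, almost surely
\begin{equation}
F(v(t))=F(v(0))+\int_0^t(\calL F)(v(t'))\,dt'.
\label{e2}
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lma.e1} to $F_{i+1}-F_i$. We see that $\calL F_i$ converges in
$L^2(\mu)$ to a limit $\calL F$, with
$\norm{\calL F-\calL F_i}_\mu\leq Ci2^{-\sigma i}$. By the same lemma, the limit does
not depend on the choice of the $F_i$.

In the expression \eqref{e1} for $\calL F_i$, replace $\calN_n$ by $\calN_n^M$ with
$M=2^{8i}$. The result is a polynomial of degree at most $d+2$ in the modes
$n\leq2^{8i}$. The derivatives of $F_i$ in $u_n$ and $\overline{u_n}$ have norms at
most $C(n+1)^{1/2}$. So, by \eqref{A1} and \eqref{A5}, the error made is at most
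$C2^{3i/2}2^{-8i/3}$. Hence $\calL F\in\calP_{d+2}$.

For the polynomials $F_i$, identity \eqref{e2} is the chain rule for absolutely
continuous functions. By \eqref{A1}, the convergences $F_i\to F$ and
$\calL F_i\to\calL F$ hold in every $L^q(\mu)$, $q<\infty$. Condition (a) allows us to
pass to the limit.
\end{proof}

\section{Uniqueness and convergence}\label{sec.f}

\begin{theorem}\label{thm.f1}
Let $v$ be an admissible solution on a probability space $\Omega$. Then each $v_k$ is
a real analytic function from $\bbR$ to $L^1(\Omega)$, and
\begin{equation}
\partial_t^mv_k(t)=(\calL^mu_k)(v(t)),\qquad m\geq0.
\label{f1}
\end{equation}
\end{theorem}

\begin{proof}
By Lemma~\ref{lma.e2}, we have $\calL^mu_k\in\calP_{2m+1}$ for all $m$. Iterating
\eqref{e2} and using (a), we see that $v_k$ is smooth with values in $L^1(\Omega)$
and that \eqref{f1} holds.

Apply \eqref{f1} to the solution $u^\infty$, whose law at each time is $\mu$. By
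\eqref{d11},
$$
\norm{\calL^mu_k}_\mu\leq C_k^{m+1}m!.
$$
Now return to an arbitrary $v$, and take $q\geq2$ in (a). By \eqref{A1},
\begin{equation}
\sup_{\abs{t}\leq T}\E\abs{\partial_t^mv_k(t)}\leq C_T(q-1)^{m+1/2}C_k^{m+1}m!.
\label{f2}
\end{equation}
This proves the analyticity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
\emph{Step 1: uniqueness.}
Let $v$ and $\wt v$ be admissible solutions on one probability space with
$v(0)=\wt v(0)$. By Theorem~\ref{thm.f1}, the function $v_k-\wt v_k$ is analytic on
$\bbR$, and all its derivatives vanish at $t=0$. Hence $v=\wt v$ almost surely.

\emph{Step 2: the flow.}
In the same way, the analytic function
$$
t\longmapsto u_k^\infty(t)-\E\bigl(u_k^\infty(t)\mid u^\infty(0)\bigr)
$$
vanishes identically. Since the coefficients are continuous in $t$, the whole
trajectory $u^\infty$ is almost surely a Borel function of $u^\infty(0)$. We define
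$\Phi$ to be this function. By Lemma~\ref{lma.d2} and Proposition~\ref{prp.d4}, each
$\Phi_t$ preserves $\mu$, and $\Phi_tu$ is an admissible solution. From (b) and
\eqref{A5} we get
\begin{equation}
\int\sup_{\abs{t}\leq T}\abs{(\Phi_tu)_n}^2\,d\mu\leq C_T\,\frac{\log^2(n+2)}{n+1}.
\label{f3}
\end{equation}
So almost every trajectory lies in $C(\bbR;H^{-s}_+)$ for all $s>0$.

If $v$ is an admissible solution, then so is $\Phi_tv(0)$, because $\Phi_t$ preserves
$\mu$. Now Step 1 gives (ii). Applying (ii) to $t\mapsto\Phi_{t+t'}u$, we obtain the
group law.

\emph{Step 3: the Galerkin approximations.}
The flows $\Phi^M_t$ preserve $\mu$. By \eqref{A5}, they satisfy \eqref{f3}
uniformly in $M$, and the time derivative of each coefficient is bounded in
$L^2(\mu)$ uniformly in $M$ and $t$. So the laws of the trajectories $\Phi^Mu$ are
tight in $C(\bbR;H^{-s}_+)$.

Let $v$ be a limit in law of a subsequence. Every $v(t)$ has the law $\mu$, and for
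every $J$
$$
\E\Bigl\lvert v_n(t)-v_n(0)+i\int_0^t\calN_n^J(v(t'))\,dt'\Bigr\rvert
\leq\abs{t}\,\norm{\calN_n-\calN_n^J}_\mu.
$$
Letting $J\to\infty$, we see that $v$ is admissible. By (ii), it has the same law as
$\Phi u$. Thus the whole sequence $\Phi^Mu$ converges to $\Phi u$ in law.

Let $\rho$ be the distance in $C([-T,T];H^{-s}_+)$, truncated at $1$. Given
$\eps>0$, choose a continuous map $\Psi:H^{-s}_+\to C([-T,T];H^{-s}_+)$ with
$\int\rho(\Phi u,\Psi u)\,d\mu<\eps$. The functional $v\mapsto\rho(v,\Psi v(0))$ is
bounded and continuous, so
$$
\int\rho(\Phi^Mu,\Psi u)\,d\mu\to\int\rho(\Phi u,\Psi u)\,d\mu.
$$
Hence $\limsup_M\int\rho(\Phi^Mu,\Phi u)\,d\mu\leq2\eps$, which proves (iii).

Finally, since $\Phi_t^M$ preserves $\calE^M$ and $\mu$, we have
$$
\norm{\calE^J\circ\Phi_t^M-\calE^M}_\mu=\norm{\calE^J-\calE^M}_\mu.
$$
Let $M\to\infty$, using (iii) and Fatou's lemma, and then let $J\to\infty$. We get
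$\calE\circ\Phi_t=\calE$. The same argument applies to $\calM$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main2}]
Only the last assertion remains to be proved. By \eqref{e2} and \eqref{f2}, the
function $u_k^\infty$ is almost surely smooth, and for some $r>0$ and all $T$
$$
\E\sum_{m\geq0}\frac{r^m}{m!}\int_{-T}^T\abs{\partial_t^mu_k^\infty(t)}\,dt<\infty.
$$
So $u_k^\infty$ is almost surely real analytic.

The process $u_k^\infty(t)-u_k^\infty(t;y)$ is stationary. By Birkhoff's theorem and
Proposition~\ref{prp.c4}, the limit
$$
\lim_{T\to\infty}\frac1{2T}\int_{-T}^T\abs{u_k^\infty(t)-u_k^\infty(t;y)}^2\,dt
$$
exists almost surely and has expectation at most $C_ke^{-\delta y}$. Hence it tends
to zero almost surely as $y\to\infty$ along the integers. As $u_k^\infty(t;y)$ is a
trigonometric polynomial in $t$, this is almost periodicity in the sense of
Besicovitch.
\end{proof}

\section{Example}\label{sec.g}

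For $k=0$, formula \eqref{a5} reads
$$
u_0^\infty(t)=\sum_{j\geq1}\alpha_j\,e^{-i\psi_j}e^{-it(\gamma-d_j)}.
$$
By Theorem~\ref{thm.main2}, this is a standard complex Gaussian variable for each $t$.
On the Gaussian side we have
$$
\calN_0=\sum_{i,l\geq1}u_iu_l\overline{u_{i+l}}-\abs{u_0}^2u_0.
$$
Wick's formula gives $\int\calN_0\overline{u_0}\,d\mu=-2$ and
$$
\norm{\calN_0}_\mu^2=2\sum_{i,l\geq1}\frac1{(i+1)(l+1)(i+l+1)}+6=8.
$$
This agrees with the finite rank computation, since \eqref{d8} and \eqref{b5} give
$$
\E_N[\calN_0]=-4\Re\E_N\calN_0\overline{u_0}\to8.
$$
In terms of the residues of $1/D$, we obtain the identities
$$
\E\sum_j\alpha_j^2=1,\qquad \E\sum_j\alpha_j^2(d_j-\gamma)=2,\qquad
\E\sum_j\alpha_j^2(d_j-\gamma)^2=8.
$$

\appendix
\section{Background on Gaussian polynomials}

We recall the standard facts used above; see \cite{J} for the general theory. If $F$
lies in the $L^2(\mu)$-closure of the polynomials of degree at most $d$, then by
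hypercontractivity
\begin{equation}
\norm{F}_{L^q(\mu)}\leq(q-1)^{d/2}\norm{F}_\mu,\qquad q\geq2.
\label{A1}
\end{equation}

Put $x_j=u_{j-1}$ and $x_{-j}=\overline{u_{j-1}}$ for $j\geq1$. For $j\neq0$ let
$$
\mathsf A_j=\frac1{\abs{j}}\frac{\partial}{\partial x_{-j}},\qquad
\mathsf B_j=x_j-\mathsf A_j=\mathsf A_{-j}^*.
$$
Then $\abs{j}^{1/2}\mathsf A_j$ and $\abs{j}^{1/2}\mathsf B_j$ are normalised
annihilation and creation operators. Multiplication by the Wick product
$\wick{x_{j_1}\cdots x_{j_r}}$ is obtained by expanding
$\prod(\mathsf A_{j_i}+\mathsf B_{j_i})$ and placing all the $\mathsf B$'s on the
left. Let $K(\mathbf i,\mathbf j)$, with $\mathbf i$ and $\mathbf j$ of length at
most three, be the matrix of an operator of norm $\norm{K}$ between the corresponding
$\ell^2$ spaces. Then for $F$ of degree at most $d$,
\begin{equation}
\Bigl\lVert\sum_{\mathbf i,\mathbf j}K(\mathbf i,\mathbf j)
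\prod_r\abs{i_r}^{1/2}\mathsf B_{i_r}\prod_r\abs{j_r}^{1/2}\mathsf A_{j_r}\,F\Bigr\rVert_\mu
\leq C_d\norm{K}\,\norm{F}_\mu.
\label{A2}
\end{equation}
Indeed, on each Wiener chaos this operator is a constant multiple of $K\otimes I$
followed by symmetrisation.

For $r=1,2,3,4$, an elementary convolution estimate gives
\begin{equation}
\kappa_r(p):=\sum_{\substack{j_1+\dots+j_r=p\\ j_1,\dots,j_r\neq0}}\frac1{\abs{j_1\cdots j_r}}
\lesssim\frac{\log^{r-1}(2+\abs{p})}{1+\abs{p}}.
\label{A3}
\end{equation}
In terms of Wick products,
\begin{equation}
\calN_n=\sum_{i-j+l=n}\wick{u_i\overline{u_j}u_l}-2\calM u_n,\qquad
\calE=\sum_{i-j+l-n=0}\wick{u_i\overline{u_j}u_l\overline{u_n}}-2\calM^2.
\label{A4}
\end{equation}
The same formulas hold for $\calN_n^M$ and $\calE^M$, with only the modes up to $M$
retained. We have $\norm{\calM-\calM^M}_\mu^2\leq1/M$. The squared norms of the two
sums in \eqref{A4} are bounded by multiples of $\kappa_3(n+1)$ and $\kappa_4(0)$. In
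the first sum, the terms with an index larger than $M$ have squared norm at most
$C\sum_{\abs{j}>M}\abs{j}^{-1}\kappa_2(n+1-j)$. Hence $\calN_n^M$, $\calE^M$ and
$\calM^M$ converge in $L^2(\mu)$, and
\begin{equation}
\sup_M\norm{\calN_n^M}_\mu^2\lesssim\frac{\log^2(n+2)}{n+1},\qquad
\norm{\calN_n-\calN_n^M}_\mu\lesssim M^{-1/3}\quad(M\geq2n+2),
\label{A5}
\end{equation}
with absolute constants.

\end{document}
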